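\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Lat}{\mathcal G}
\newcommand{\Med}{\mathcal M}
\newcommand{\Net}{\mathcal N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbD}{\mathbb D}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\SLE}{\mathrm{SLE}_4}

\title{Critical random-cluster interfaces with $q=4$ converge to $\SLE$\\ on every planar lattice with the symmetries of the square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dobrushin interface of the critical random-cluster model with $q=4$ converges to chordal $\SLE$ on every doubly periodic planar graph invariant under a reflection and a quarter turn. This is the random-cluster representation of the four-state Potts model. The result covers graphs whose critical point is only known numerically, such as the square-octagon lattice.

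The proof uses neither self-duality nor any form of integrability. Crossing estimates come from a Lee--Yang theorem for the loop representation. Conformal invariance comes from comparing reflection positivity along the axes with reflection positivity along the diagonals.
\end{abstract}

\section{Introduction}

\paragraph{Main statement.}
The scaling limit of a critical planar lattice model is expected to be conformally invariant and independent of the lattice. Most known proofs of conformal invariance start from an exact identity that holds only for special lattices and weights. This paper establishes both properties for one interacting model, on a class of lattices defined by symmetry alone.

On a finite graph, the random-cluster measure with parameters $p\in(0,1)$ and $q\ge1$ gives to a set $\om$ of \emph{open} edges a probability proportional to
\[
\big(\tfrac p{1-p}\big)^{o(\om)}q^{k(\om)},
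\]
where $o(\om)$ counts open edges and $k(\om)$ counts clusters. On a doubly periodic planar graph $\Lat$ the model has a critical point $p_c=p_c(\Lat,q)$. Consider a simply connected piece of $\Lat$ with two boundary points $a,b$, one boundary arc being wired and the other free. The \emph{interface} is the curve from $a$ to $b$ that separates the cluster of the wired arc from the dual cluster of the free arc. These \emph{Dobrushin domains} are defined precisely in Section~\ref{sec:def}.

\begin{theorem}\label{thm:main}
Let $\Lat$ be a connected, locally finite planar graph invariant under translations by $\bbZ^2$, the rotation by $\pi/2$ about the origin, and the reflection in the vertical axis. Let $q=4$ and $p=p_c(\Lat,4)$.

Let $\Omega$ be a Jordan domain with distinct boundary points $a,b$. Let $(\Omega_\delta,a_\delta,b_\delta)$ be Dobrushin domains of $\delta\Lat$ such that $a_\delta\to a$, $b_\delta\to b$ and $\partial\Omega_\delta\to\partial\Omega$ uniformly as curves. Then, as $\delta\to0$, the interface converges in law to chordal $\SLE$ in $\Omega$ from $a$ to $b$, for the uniform distance between curves modulo reparametrisation.
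\end{theorem}

Duminil-Copin and Manolescu \cite{DM} proved that the phase transition is sharp on these graphs. They asked how the theory of the critical model could be carried over to them from the square lattice, in the absence of integrability. Duminil-Copin and Tassion \cite{DT} showed that on such a graph either the transition is discontinuous or uniform crossing estimates hold at $p_c$.

Much more is known for integrable weights. For $1\le q\le4$ the transition is continuous on $\bbZ^2$ \cite{DST} and on periodic isoradial graphs \cite{DLM}. Building on the rotational invariance of \cite{DKKMO}, Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} proved that the associated six-vertex height function converges to the Gaussian free field. Conformal invariance on $\bbZ^2$ was then obtained for $q=4$ in \cite{ADHLM}, and is announced for all $1\le q\le4$ in \cite{OAI}. Hansen and Manolescu \cite{HM} transferred the full-plane limit to periodic isoradial graphs by star--triangle transformations. For $q=2$, the fermionic structure allows one to treat general periodic graphs \cite{Che}.

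As far as we know, for $q\geq 1$ other than $2$ no scaling limit had been identified outside the integrable setting. Theorem~\ref{thm:main} applies for instance to the square-octagon lattice and to its dual, the Union Jack lattice; see \cite{Jac} for numerical values of their critical points.

\paragraph{Consequences for the Potts model.}
Under the Edwards--Sokal coupling, a Dobrushin domain carries the four-state Potts model with one monochromatic arc and one free arc. The theorem describes the scaling limit of the outer boundary of the Fortuin--Kasteleyn cluster of the monochromatic arc. This limit is the same for all the lattices considered.

\paragraph{Strategy of the proof.}
Give each loop separating primal from dual clusters an independent uniform sign. Let $h$ be the height function that jumps by this sign across the loop. The probability that a point lies to the right of the interface is a correlation function of $h$, and it suffices to show that it is asymptotically harmonic.

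\begin{description}
\item[\emph{Step 1.}] \emph{Crossing estimates hold at $p_c$.} Loops have weight $2$, so their signs form a local spin system, which satisfies a Lee--Yang theorem. The resulting fourth moment inequality rules out phase coexistence, and \cite{DT} applies. The tools are those of Asano \cite{Asa} and Newman \cite{New}.

\item[\emph{Step 2.}] \emph{The Laplacian of $h$ is asymptotically uncorrelated with its mirror image.} Reflection positivity \cite{FILS} represents the variance of $h$ by a positive measure on pairs (energy, momentum). Positivity for the axes shows that the variance is, on average, larger along the diagonals than along the axes. Positivity for the diagonals shows the opposite. This forces the energy to match the modulus of the momentum.

The spectral measure, and the use of its concentration to obtain harmonicity, are taken from \cite{DKLM}. There the concentration is deduced from rotational invariance. The comparison above replaces that input.

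\item[\emph{Step 3.}] \emph{Harmonicity holds under arbitrary planar boundary conditions.} We break the boundary condition of a square into four pieces. We then carry these, by analytic continuation, to one side of a line, where Step 2 applies. The continuation is modelled on the Reeh--Schlieder theorem \cite{RS}.
\end{description}
The passage from harmonicity to $\SLE$ is the martingale argument of Schramm and Sheffield \cite{SS}, with tightness supplied by Kemppainen and Smirnov \cite{KS}.

\paragraph{Open questions.}
We do not treat graphs with a rotation of angle $\pi/3$, such as the kagome lattice, nor cluster weights $q<4$. We also do not prove convergence of the full loop ensemble.

\paragraph{Organisation of the paper.}
Section~\ref{sec:def} contains the definitions. Steps 1, 2 and 3 occupy Sections~\ref{sec:rsw}, \ref{sec:two} and \ref{sec:bc}. The theorem is proved in Section~\ref{sec:proof}, and Section~\ref{sec:ext} comments on its hypotheses.

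\section{Notation and basic facts}\label{sec:def}

\subsection{Graph definitions}

\paragraph{The lattice.}
Fix $\Lat$ as in Theorem~\ref{thm:main}, with multiple edges allowed, and set $q=4$. The origin is a vertex of $\Lat$ or of its dual. The theorem is invariant under duality, so we assume the former. Write $\La_n=[-n,n]^2$. Constants $c,C>0$ may depend on $\Lat$ and change from line to line.

Let $\Med$ be the medial graph of $\Lat$, embedded with the same symmetries. Its vertices are the edges of $\Lat$. Its faces are the vertices of $\Lat$ (\emph{primal} faces) and the faces of $\Lat$ (\emph{dual} faces). A \emph{mirror} is a line of reflection symmetry. Mirrors occur at bounded spacing in both axis directions and in both diagonal directions.

\paragraph{Networks and loops.}
A \emph{network} is a $4$-regular plane graph whose faces are labelled primal and dual in chessboard fashion. Closed edges carrying no vertex are allowed. A network is \emph{plain} in a region if it coincides there with $\Med$.

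A configuration $\om$ declares each vertex open or closed. At an open (closed) vertex, join the four half-edges in pairs so that the two primal (dual) faces merge. This gives disjoint simple \emph{loops}, which we orient with the primal faces on their left. Let $\ell(\om)$ be their number.

Consider the planar graph whose vertices are the primal faces and whose edges are the vertices of the network. For it, $\ell(\om)-2k(\om)-o(\om)$ does not depend on $\om$. Hence, on a finite network $\Net$, its random-cluster measure is
\begin{equation}\label{eq:loop}
\phi_\Net(\om)\propto x^{o(\om)}2^{\ell(\om)},\qquad x=\frac p{2(1-p)}.
\end{equation}

\paragraph{Signs and heights.}
Give each loop $L$ an independent uniform sign $\sigma_L$, and let $\sigma(e)$ be the sign of the loop through an edge $e$ of the network. We keep the notation $\phi_\Net$ for the joint law. By \eqref{eq:loop}, the weight of $\sigma$ is the product over the vertices of
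\begin{equation}\label{eq:vertex}
\mathbf 1[\sigma\text{ is constant on the closed pairs}]+x\,\mathbf 1[\sigma\text{ is constant on the open pairs}].
\end{equation}
Let $\chi_L$ be the indicator of the region to the right of $L$. The height function is defined on faces, up to an additive constant, by
\[
h(z)-h(z')=\sum_L\sigma_L\big(\chi_L(z)-\chi_L(z')\big).
\]
It changes by $\sigma(e)$ when $e$ is crossed from its primal face to its dual face. Its increments are thus local functions of $\sigma$.

\paragraph{Cuts, scars and walls.}
A \emph{cut} is a simple arc or closed curve that avoids the vertices of $\Med$, crosses edges transversally and visits each face at most once. Any simple polygonal path at large scale is followed by a cut up to a bounded distance. Such bounded corrections play no role and are left implicit.

A \emph{scar} along an arc is obtained by severing the edges that the arc crosses and rejoining the half-edges, from both sides, by a planar pairing. The result is again a network. A \emph{wall} is the scar, along an arc between two primal faces, that joins on each side the two half-edges bounding each dual face visited. Its effect is to wire together the vertices of $\Lat$ on the arc.

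\paragraph{Dobrushin domains.}
Let $\Omega$ be the interior of a closed cut. Let $a,b$ be two of its crossing points with $\Med$, with an even number of crossing points on each arc between them. Along each arc, join the inner half-edges in consecutive pairs. One arc is then wired and the other free. We name $a,b$ so that the wired arc is on the left when going from $a$ to $b$. A configuration consists of loops and of one simple curve $\gamma$ from $a$ to $b$, the interface. Its law is \eqref{eq:loop} for the network obtained by joining $b$ to $a$ outside $\Omega$.

\subsection{Basic properties of the random-cluster model}

We use freely the FKG inequality, the domain Markov property, comparison of boundary conditions, finite energy and duality \cite{Gri}. The free and wired measures on $\Lat$ are $\phi^0$ and $\phi^1$.

The following facts are also standard. A translation-invariant limit of finite-volume measures has at most one infinite primal cluster and at most one infinite dual cluster \cite{BK}. It therefore satisfies the DLR equations, and still does after conditioning on a translation-invariant event. A DLR measure lies stochastically between $\phi^0$ and $\phi^1$. It equals $\phi^0$ if it has no infinite primal cluster, and $\phi^1$ if it has no infinite dual cluster.

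\begin{theorem}[{\cite[Thm.~2, Cor.~3 and 4]{DT}}]\label{thm:DT}
For $p\ne p_c$ one has $\phi^0=\phi^1$. At $p_c$, one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)},noitemsep]
\item $\phi^0\ne\phi^1$, there is no infinite primal cluster under $\phi^0$, and there is no infinite dual cluster under $\phi^1$.
\item For each $\rho>0$, the probability of crossing $[0,\rho n]\times[0,n]$ horizontally is bounded away from $0$ and $1$, uniformly in $n$ and in the boundary conditions on $[-n,(\rho+1)n]\times[-n,2n]$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sheffield; see {\cite[Thm.~1.5]{DRT}}]\label{thm:noco}
No translation-invariant measure on $\Lat$ satisfying the FKG inequality has almost surely both a unique infinite primal cluster and a unique infinite dual cluster.
\end{theorem}

\section{Crossing estimates at the critical point}\label{sec:rsw}

Step 1 is the following statement.

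\begin{proposition}\label{prop:rsw}
For $q=4$, alternative \textup{(ii)} of Theorem~\ref{thm:DT} holds.
\end{proposition}

It rests on a moment inequality for loops. Given weights $w(e)\ge0$ on the medial edges, put $w(L)=\sum_{e\in L}w(e)$ and $S=\sum_Lw(L)^2$.

\begin{lemma}\label{lem:LY}
Let $\nu$ be the random-cluster measure with $q=4$ and any $p$ on the torus $\Lat/n\bbZ^2$, possibly conditioned on the states of some edges. Then
\begin{equation}\label{eq:LY}
\nu[S^2]\le192\,\nu[S]^2\qquad\text{and}\qquad \mathrm{Var}_\nu(S)\le11\,\nu\Big[\sum_Lw(L)^4\Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\nu$ be the measure with weights $x^{o(\om)}2^{\ell(\om)}$ and the same conditioning. By Euler's formula, $\ell=2k+o-2g+\mathrm{const}$, where $g\in\{0,1\}$ is the genus of a thickening of $\om$. Hence $\nu/4\le\tilde\nu\le4\nu$.

Orient the medial edges with primal faces on their left. Each medial vertex has two incoming half-edges, to which we attach variables $y_1,y_2$, and two outgoing ones, with variables $z_1,z_2$. Its two states are the two bijections between them. Associate to the vertex the polynomial
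\[
(1+y_1z_1)(1+y_2z_2)+x(1+y_1z_2)(1+y_2z_1),
\]
keeping only the relevant term if its state is prescribed.

This polynomial has no zero in the open unit polydisc. Indeed, at a zero the cross-ratio of $y_1,y_2,-1/z_1,-1/z_2$ would be negative. These points would then lie on a circle, with the first two separating the last two. But the unit disc meets this circle in an arc, which contains the first two points and neither of the others.

Take the product over all vertices. For each medial edge $e$, with variables $y,z$ at its ends, replace $A+By+Cz+Dyz$ by $A+Dt_e$. This is Asano's contraction, and it preserves the absence of zeros in the polydisc: setting $y=z$ shows that $A\ne0$ and $|D|\le|A|$. After all contractions we obtain
\[
\sum_\om x^{o(\om)}\prod_L\Big(1+\prod_{e\in L}t_e\Big).
\]

By continuity we may assume $w>0$. Let $Y=\sum_L\sigma_Lw(L)$ and take $t_e=e^{-2\zeta w(e)}$. We find that the even entire function $\tilde\nu[e^{\zeta Y}]$ has only imaginary zeros. By Hadamard's theorem it equals $\prod_j(1+\zeta^2/r_j^2)$ with $r_j$ real, so $\tilde\nu[Y^4]\le3\tilde\nu[Y^2]^2$. Averaging over the signs, this reads
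\[
3\tilde\nu[S^2]-2\tilde\nu\Big[\sum_Lw(L)^4\Big]\le3\tilde\nu[S]^2 .
\]
Thus $\mathrm{Var}_{\tilde\nu}(S)\le\frac23\tilde\nu[\sum w(L)^4]$. Since $\sum w(L)^4\le S^2$, also $\tilde\nu[S^2]\le3\tilde\nu[S]^2$. Comparing $\nu$ with $\tilde\nu$ gives \eqref{eq:LY}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rsw}]
Assume (i), and let $\rho^0<\rho^1$ be the densities of open edges under $\phi^0$ and $\phi^1$ at $p_c$. Choose $p_n$ so that the measure on the $n$-th torus has mean density $(\rho^0+\rho^1)/2$, and let $\nu$ be a subsequential local limit. By monotonicity in $p$ and uniqueness off $p_c$, its parameter is $p_c$. It is translation invariant and satisfies the FKG inequality. Write
\[
\nu=s_0\phi^0+s_1\phi^1+s_2\nu',
\]
where under $\nu'$ there are both an infinite primal and an infinite dual cluster. By Theorem~\ref{thm:noco}, $s_2<1$. Up to exchanging primal and dual, we may assume $s_0>0$.

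Under $\phi^0$ and $\phi^1$ all loops are finite. Under $\nu'$ exactly one is infinite, namely the common boundary of the two infinite clusters. In all cases, whether two given edges lie on the same loop is almost surely decided in a finite region. Hence \eqref{eq:LY} holds for finitely supported $w$ under $\nu$, also after conditioning on finitely many edges.

We first show that $s_2=0$. Let $\rho$ be the spatial density of open edges, and $m$ that of medial edges on an infinite loop. Then $\{m>0\}$ is almost surely the event of coexistence. On this event $\rho>\rho^0$ almost surely, since $\phi^0$ is the only invariant DLR measure of density at most $\rho^0$.

Suppose $s_2>0$, and let $A$ be the event that $K$ given edges are closed. Apply the first inequality of \eqref{eq:LY} to $\nu[\,\cdot\,|A]$, with $w$ the uniform probability on the medial edges of $\La_n$. As $n\to\infty$, $S\to m^2$ boundedly in probability. With the Cauchy--Schwarz inequality we get
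\[
\nu[A]\,\nu[m^4\mathbf 1_A]\le192\,\nu[m^2\mathbf 1_A]^2\le192\,\nu[m^4\mathbf 1_A]\,\nu[A\cap\{m>0\}].
\]
By finite energy $\nu[m^4\mathbf 1_A]>0$, so this factor cancels. Now choose the $K$ edges independently and uniformly in a box, average, and let the box grow. This gives
\[
s_0(1-\rho^0)^K\le192\,\nu\big[(1-\rho)^K\mathbf 1_{m>0}\big],
\]
which is false for large $K$. Hence $s_2=0$ and $\nu=\frac12(\phi^0+\phi^1)$.

Pick an edge of $\Lat$ whose marginal differs under $\phi^0$ and $\phi^1$. Consider the two medial edges adjacent to it at one of its endpoints. They lie on different loops exactly when the edge belongs to an open cycle. The probabilities $\pi_0,\pi_1$ of this event under $\phi^0,\phi^1$ are different, since they determine the marginals by the DLR equations.

Let $w$ be the indicator of $K$ translates of this pair, and let their mutual distances tend to infinity. In the limit no loop meets two pairs. Then $\phi^i[S]\to K(4-2\pi_i)$ and $\sum w(L)^4\le16K$. The second inequality of \eqref{eq:LY} gives $K^2(\pi_0-\pi_1)^2\le176K$ for every $K$, a contradiction.
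\end{proof}

\textbf{From now on $p=p_c$.} By the usual gluing of crossings, there is $c_0>0$ such that, for $r$ large, $R\ge2r$ and any boundary conditions $\xi$,
\begin{equation}\label{eq:arm}
\phi^\xi_{\La_R\setminus\La_r}[\text{an open path crosses the annulus}]\le(r/R)^{c_0}.
\end{equation}
The same holds for dual paths and for translated annuli. In particular $\phi^0=\phi^1=:\phi$, and all loops are finite.

Let $F$ be a finite family of scars in $\Med$, and let $\ell_F-\ell$ be the change that it causes in the number of loops. Set $\br F=\phi[2^{\ell_F-\ell}]$, and let $\phi_F$ be the measure $\phi$ weighted by $2^{\ell_F-\ell}/\br F$. Thus $\br F$ is the infinite-volume limit of a ratio of partition functions, and $\phi_F$ is the limit of the measures of the scarred networks. The next lemma collects the consequences of the crossing estimates that we need.

\begin{lemma}\label{lem:tools}
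\begin{enumerate}[label=\textup{(\alph*)}]
\item If a network is plain in $\La_{2r}\setminus\La_r$, except possibly for walls, then the expected number of crossings of this annulus by loops is at most $C$.
\item Suppose two networks agree outside $\La_r$ and are plain in $\La_R\setminus\La_r$, except possibly for walls. Then the laws of the partition of the edges outside $\La_R$ into loops differ by at most $C(r/R)^{c_0}$ in total variation.
\item Let $K_1,\dots,K_j$ be disjoint compact segments. There is $C=C(K_1,\dots,K_j)$ such that, for $N$ large and any scars $F_i$ along $NK_i$,
\[
C^{-1}\le\frac{\br{F_1\cdots F_j}}{\br{F_1}\cdots\br{F_j}}\le C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Reveal one by one the dual clusters of the annulus that touch its inner boundary. Removing these clusters, or adding walls, only lowers the probability of a further dual crossing. By \eqref{eq:arm}, the number of crossing dual clusters has a geometric tail. The number of crossings by loops is at most twice as large.

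(b) Outside $\La_r$, both measures dominate the one obtained by deleting $\La_r$. The latter has an open circuit in the annulus with probability at least $1-C(r/R)^{c_0}$. Use the increasing coupling that reveals its innermost such circuit from the inside. The configurations may be taken equal outside this circuit, which no loop crosses.

(c) Work in finite volume. It suffices to show that adding $F_1$ multiplies the partition function by a factor which, up to constants, does not depend on the presence of the other scars.

Take a plain ring $U$ of width of order $N$ that separates $NK_1$ from the other segments. Let $A$ be the event that a fixed dual circuit in the middle of $U$ is dual-open. On $A$, the weight \eqref{eq:loop} factorises into an inner and an outer part. It is therefore enough to show that the probability of $A$ is the same, up to constants, with or without each group of scars.

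This probability lies between $\phi^1_U[A]$ and $\phi^0_U[A]$. Under $\phi^0_U[\,\cdot\,|A]$ there are, with probability at least $c$, open circuits in the inner and outer quarters of $U$. Reveal the innermost and the outermost such circuit. Wiring them to each other changes probabilities by a factor of at most $4$, and gives a measure that dominates $\phi^1_U$. Hence $c\,\phi^0_U[A]\le4\phi^1_U[A]$.
\end{proof}

\section{The Laplacian of the height function in the plane}\label{sec:two}

Fix a smooth function $f$ with support in $(-\frac12,\frac12)^2$; constants may now depend on $f$. Let $f_N=f(\cdot/N)$, let $\Delta$ be the nearest-neighbour Laplacian of $\bbZ^2$, and set
\[
X_N=\sum_{z\in\bbZ^2}\Delta f_N(z)\,h(z).
\]
The coefficients are $O(N^{-2})$ and sum to zero, so $X_N$ is a local function of $\sigma$. Step 2 takes the following form.

\begin{proposition}\label{prop:null}
Let $\theta_N$ be the reflection in the line $\{z_1=\lfloor3N/4\rfloor\}$. Then $\phi[X_N\cdot\theta_NX_N]\to0$ as $N\to\infty$.
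\end{proposition}

We state reflection positivity in a form that allows scars, as this will be needed in Section~\ref{sec:bc}. An \emph{insertion} is a pair $\mathbf F=(F,O)$, where $F$ is a finite family of disjoint scars and $O$ is a real function of finitely many signs of the scarred network. Put $\br{\mathbf F}=\br F\,\phi_F[O]$. Insertions with disjoint scars are multiplied by taking the union of the scars and the product of the functions.

Let $M$ be a mirror with reflection $\theta$. Let $n$ be one of the eight vectors $\pm e_1$, $\pm e_2$, $\pm e_1\pm e_2$, orthogonal to $M$. An insertion is \emph{ahead} of $M$ if its scars lie strictly on the side to which $n$ points, and $O$ involves only edges that meet this open half-plane. Write $\tau_z$ for the translation by $z$.

\begin{lemma}\label{lem:RP}
The form $(\mathbf F,\mathbf G)=\br{\theta\mathbf F\cdot\mathbf G}$ is positive semi-definite on the span of the insertions ahead of $M$. On the associated Hilbert space, $\tau_n$ induces a self-adjoint operator $T$ with $0\le T\le1$. Translations parallel to $M$ induce unitary operators that commute with $T$.
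\end{lemma}

\begin{proof}
Take a $\theta$-symmetric finite volume and use the weights \eqref{eq:vertex}. The mirror meets $\Med$ at edges that cross it, and at vertices with two half-edges on either side. At such a vertex, let $(s,s')$ and $(t,t')$ be the signs on the two sides, in mirror order. The two terms of \eqref{eq:vertex} are then positive multiples of the kernels $\mathbf 1[s=t,s'=t']$ and $\mathbf 1[s=s']\mathbf 1[t=t']$. Both are positive semi-definite. Summing over the signs on each side and passing to the limit proves the first claim.

The statement on parallel translations and the symmetry of $\tau_n$ follow from translation invariance. The line $M+n/2$ is also a mirror, and positivity for it gives $(\mathbf F,\tau_n\mathbf F)\ge0$. Finally, $(\mathbf F,\tau_{jn}\mathbf F)$ is bounded in $j$ for fixed $\mathbf F$. Iterating the Cauchy--Schwarz inequality then gives $\|\tau_n\mathbf F\|\le\|\mathbf F\|$.
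\end{proof}

For $z\in\bbZ^2$ let $V(z)=\phi[(h(z)-h(0))^2]$, the expected number of loops separating $0$ from $z$. Such a loop crosses a fixed path from $0$ to $z$, and has a large diameter unless it does so near an endpoint. Since loops are finite, $V(z)=o(|z|)$.

\begin{lemma}\label{lem:spec}
Let $(n,n')$ be $(e_1,e_2)$ or $(e_1+e_2,e_2-e_1)$. There is a positive measure $\mu_n$ on $([0,1]\times(-\pi,\pi])\setminus\{(1,0)\}$ such that, for all integers $i\ge0$ and $j$,
\begin{equation}\label{eq:V}
V(in+jn')=2\int(1-\lambda^i\cos jk)\,d\mu_n(\lambda,k).
\end{equation}
\end{lemma}

\begin{proof}
Take the mirror through $0$ orthogonal to $n$, and let $U$ be the unitary operator induced by $\tau_{n'}$. For $z=in+jn'$ with $i\ge0$, let $v(z)$ be the vector $h(z)-h(0)$, and set $P_z=T^iU^j$. Then $v(z+z')=v(z)+P_zv(z')$, and so
\[
(1-P_{z'})v(z)=(1-P_z)v(z').
\]
Apply the joint spectral theorem to $(T,U)$, so that $P_z$ becomes multiplication by $\zeta_z=\lambda^ie^{\mathrm ijk}$. The component of $v(z)$ at $(\lambda,k)=(1,0)$ is linear in $z$. It vanishes, because $\|v(z)\|^2\le V(z)=o(|z|)$. Away from this point, the last display says that $v(z)$ is $1-\zeta_z$ times a function that does not depend on $z$. Hence there is a positive measure $\mu_n$ with
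\begin{equation}\label{eq:inner}
(v(z),v(z'))=\int\overline{(1-\zeta_z)}\,(1-\zeta_{z'})\,d\mu_n .
\end{equation}

The left side equals $\frac12[V(z)+V(z')-V(z'-\theta z)]$. Taking $z=z'=jn'$ gives \eqref{eq:V} for $i=0$. Taking $z=z'=in$ gives
\[
V(in)-\tfrac12V(2in)=\int\big[2(1-\lambda^i)-(1-\lambda^{2i})\big]d\mu_n,
\]
with a non-negative integrand. Replace $i$ by $2^ri$, multiply by $2^{-r}$ and sum over $r\ge0$. Both sides telescope, which gives \eqref{eq:V} for $j=0$. The general case follows by taking $z=in$, $z'=jn'$ and real parts.
\end{proof}

Write $\mu=\mu_{e_1}$, and
\[
\alpha=1-\lambda,\qquad\beta=|1-e^{\mathrm ik}|.
\]
By \eqref{eq:V}, $\int\alpha\,d\mu_n=V(n)/2<\infty$. The next lemma is the source of conformal invariance. It says that, although $\mu$ may have infinite mass near $(1,0)$, only a finite part of it lies away from the cone $\alpha=\beta$.

\begin{lemma}\label{lem:cone}
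$\displaystyle\int\frac{(\alpha-\beta)^2}{\alpha^2+\beta^2}\,d\mu\le3V(e_1)+3V(e_1+e_2)$.
\end{lemma}

\begin{proof}
For $m>0$, average $V$ along a ray by setting
\[
I_m(z)=\sum_{r\ge1}\frac1r\Big(\frac m{m+1}\Big)^rV(rz)<\infty .
\]
For either frame $(n,n')$, \eqref{eq:V} and the series of the logarithm give
\begin{equation}\label{eq:I}
I_m(z)=\int\log|1+m(1-\zeta_z)|^2\,d\mu_n .
\end{equation}
Note also that
\[
|1+m(1-\lambda e^{\mathrm ik})|^2=(1+m\alpha)^2+m(m+1)\lambda\beta^2 .
\]
Put $A=1+m\alpha$ and $B=(1+m(m+1)\beta^2)^{1/2}$. Then $I_m(n)=\int\log A^2\,d\mu_n$ and $I_m(n')=\int\log B^2\,d\mu_n$. These are equal by the quarter turn, so
\[
I_m(n)=\int\log(AB)\,d\mu_n .
\]

For $I_{m/\sqrt2}(n+n')$, the argument of the logarithm in \eqref{eq:I} is
\[
\Big(1+\frac{m\alpha}{\sqrt2}\Big)^2+\Big(\frac{m^2}2+\frac m{\sqrt2}\Big)\lambda\beta^2\ \ge\ \frac{A^2+\lambda B^2}2\ \ge\ e^{-6\alpha}\,\frac{A^2+B^2}2 .
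\]
For $\alpha\le\frac12$ the last step follows from $\lambda\ge e^{-2\alpha}$. For $\alpha>\frac12$ it follows from $B\le1+2m\le4A$ and $e^{-3}\le1/17$. Using $\log t\ge1-1/t$, we obtain
\begin{equation}\label{eq:frame}
I_{m/\sqrt2}(n+n')-I_m(n)\ \ge\ \int\frac{(A-B)^2}{A^2+B^2}\,d\mu_n-3V(n).
\end{equation}

Apply \eqref{eq:frame} in the axis frame with parameter $m$, and in the diagonal frame with parameter $m/\sqrt2$. Add the two inequalities, and drop the non-negative integral in the second:
\[
I_{m/2}(2e_2)-I_m(e_1)\ \ge\ \int\frac{(A-B)^2}{A^2+B^2}\,d\mu-3V(e_1)-3V(e_1+e_2).
\]
The left side is at most $0$. Indeed $I_{m/2}(2e_2)=I_{m/2}(2e_1)$, and in \eqref{eq:I} we have $\frac m2(1-\lambda^2)\le m(1-\lambda)$. As $m\to\infty$, $A/m\to\alpha$ and $B/m\to\beta$, and Fatou's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:null}]
Change coordinates so that the mirror is $\{z_1=0\}$ and $f_N$ is supported in $\{z_1\ge N/5\}$. Summation by parts gives
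\[
\sum_z\Delta f_N(z)\lambda^{z_1}e^{\mathrm ikz_2}=(\alpha^2-\lambda\beta^2)\sum_zf_N(z)\lambda^{z_1-1}e^{\mathrm ikz_2}.
\]
Let $\varrho=(\alpha^2+\beta^2)^{1/2}$. Using $\lambda\le e^{-\alpha}$ and three more summations by parts in $z_2$, the last sum is at most $CN^2(1+N\varrho)^{-3}$ in modulus. Moreover $|\alpha^2-\lambda\beta^2|\le2\varrho|\alpha-\beta|+\alpha\varrho^2$. By \eqref{eq:inner},
\[
0\le\phi[X_N\cdot\theta_NX_N]\le C\int\Big(\frac{(\alpha-\beta)^2}{\varrho^2}+\alpha\Big)\frac{(N\varrho)^4}{(1+N\varrho)^6}\,d\mu .
\]
The bracket is integrable by Lemma~\ref{lem:cone}. The other factor is bounded and tends to $0$ pointwise. Dominated convergence applies.
\end{proof}

\section{Harmonicity under arbitrary boundary conditions}\label{sec:bc}

We now carry out Step 3.

\begin{proposition}\label{prop:harm}
As $N\to\infty$, $\phi_\Net[X_N\,\sigma(a)]\to0$, uniformly over finite networks $\Net$ that are plain in $\La_{2N}$ and over edges $a$ of $\Net$ outside $\La_{2N}$.
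\end{proposition}

We begin with two bounds. Write $X_N=\sum_L\sigma_LX_N(L)$, where $X_N(L)=\sum_z\Delta f_N(z)\chi_L(z)$. This number depends only on which edges of $\La_{0.6N}$ belong to $L$, and it vanishes if none does. It satisfies
\begin{equation}\label{eq:XL}
|X_N(L)|\le C .
\end{equation}

Suppose that the network is plain in $\La_{2N/3}$, and let $r\le N/100$ be dyadic. By Lemma~\ref{lem:tools}(a), the expected number of loops of diameter of order $r$ that meet $\La_{0.6N}$ is at most $C(N/r)^2$. Each has $|X_N(L)|\le C(r/N)^2$. The expected number of larger loops meeting $\La_{0.6N}$ is at most $C$. Hence, in any such network,
\begin{equation}\label{eq:X2}
\phi_\Net[X_N^2]=\phi_\Net\Big[\sum_LX_N(L)^2\Big]\le C .
\end{equation}

The core of the proof is the case of a square whose corners have been removed.

\begin{lemma}\label{lem:four}
Fix $\ep\in(0,\frac14)$. Let $K_1,\dots,K_4$ be the sides of $[-1,1]^2$, each shortened by $\ep$ at both ends. Let $F=(F_1,\dots,F_4)$ be scars along $NK_1,\dots,NK_4$, and let $O_i$ be a function of the signs of the edges of $F_i$, with $|O_i|\le1$. Then
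\[
\phi_F[X_NO_1O_2O_3O_4]\longrightarrow0\qquad\text{as }N\to\infty,
\]
uniformly in the $F_i$ and $O_i$.
\end{lemma}

\begin{proof}
Fix sequences of scars and functions indexed by $N$, and normalise by setting $\mathbf F_i=(F_i,O_i)/\br{F_i}$. Let $K_0=[-\frac23,\frac23]^2$. A \emph{placement} is a choice of $u_1,\dots,u_4\in\bbZ^2$ such that $K_0$ and the segments $K_i+u_i$ are disjoint. Call it \emph{null} if
\[
\Big\langle X_N\prod_i\tau_{Nu_i}\mathbf F_i\Big\rangle\longrightarrow0 .
\]
By Lemma~\ref{lem:tools}(c), we have to show that the placement $u_i=0$ is null.

Consider a placement, and a line in a mirror direction that avoids the five sets. After scaling by $N$, replace the line by a mirror at bounded distance. The product of the insertions on either side, including $X_N$ on its side, has bounded norm in the Hilbert space of Lemma~\ref{lem:RP}. This follows from Lemma~\ref{lem:tools}(c), applied to the segments and their mirror images, together with \eqref{eq:X2}. We deduce two rules.

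\medskip\noindent\emph{Rule 1. A placement with all four segments in $\{z_1>3/4\}$ is null.}

This follows from the Cauchy--Schwarz inequality and Proposition~\ref{prop:null}.

\medskip\noindent\emph{Rule 2. Suppose that a line orthogonal to $n$ avoids the five sets, with $K_0$ behind it. Suppose also that translating all the segments ahead of it by $tn$ gives a null placement for every large integer $t$. Then the original placement is null.}

Let $\mathbf G$ be the product of the insertions ahead of the mirror, and $\mathbf H$ the product of those behind. Fix $\kappa>0$ so small that the segments ahead remain ahead when translated by $-\kappa n$. Let $\mathbf G'=\tau_{-\lfloor\kappa N\rfloor n}\mathbf G$. The functions
\[
g_N(\zeta)=(\theta\mathbf H,T^{N\zeta}\mathbf G')
\]
are holomorphic and uniformly bounded on $\{\operatorname{Re}\zeta>0\}$. By assumption, each subsequential limit vanishes at $\kappa+t$ for all large integers $t$. These points violate the Blaschke condition, so the limit is identically zero. Hence $\br{\mathbf H\,\mathbf G}=g_N(\lfloor\kappa N\rfloor/N)\to0$.

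\medskip
It remains to reach the situation of Rule 1 by moves of the kind in Rule 2. Each move below has an arbitrary integer length, large enough in terms of the preceding ones.
\begin{itemize}[noitemsep]
\item Move the left side successively in the directions $(-1,0)$, $(-1,1)$, $(0,1)$, $(1,1)$. It ends far up and far to the right.
\item Move the bottom side in the directions $(0,-1)$, $(1,-1)$. It ends far down and far to the right.
\item Move the top side and the former left side together in the directions $(0,1)$, $(1,1)$.
\end{itemize}
The first moves of the three groups use the lines $z_1=-1+\frac\ep2$, $z_2=-1+\frac\ep2$ and $z_2=1-\frac\ep2$. Every other move is at an angle $\pi/4$ from the preceding one, whose length therefore provides a separating line. The right side does not move. At the end all four segments lie in $\{z_1>3/4\}$. Rule 1, followed by Rule 2 for each move in reverse order, shows that the initial placement is null.
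\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:harm}]
Let $Q$ be the interior of a closed cut along $\partial\La_N$. Divide the cut into four \emph{sides} by primal faces at its corners. Its inner half-edges are called \emph{legs}. We use three parameters, $0<\ep\ll\eta\ll1$ and an integer $J$.

\medskip\noindent\emph{Reduction to a pairing with few arcs between the sides.}
Insert walls in $\Net$ along the parts of $\partial Q$ within distance $\eta N$ of the corners. Given $\om$, the mean of $X_N\sigma(a)$ is $X_N(L)$, where $L$ is the loop through $a$. By \eqref{eq:XL} and Lemma~\ref{lem:tools}(b), the walls change its expectation by at most $C\eta^{c_0}$.

Now condition on the configuration outside $Q$. It induces a planar pairing $\pi$ of the legs, and we write $\phi^\pi$ for the resulting measure in $Q$. If $a$ lies on a loop that avoids $Q$, the conditional expectation is zero. Otherwise $\sigma(a)$ is the sign of a leg outside the walls, which we also call $a$.

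Let $j$ be the number of pairs of $\pi$ that join different sides. Each is realised by a piece of loop that starts on $\partial Q$ and travels a distance at least $c\eta N$. By Lemma~\ref{lem:tools}(a), the expectation of $j$ is at most $C(\eta)$. Therefore
\begin{equation}\label{eq:red}
|\phi_\Net[X_N\sigma(a)]|\le C\eta^{c_0}+C(\eta)/J+\max_{\pi:\,j\le J}\ \max_a\,|\phi^\pi[X_N\sigma(a)]| .
\end{equation}

\medskip\noindent\emph{Realising the pairing by scars.}
Fix $\pi$ with $j\le J$. We define a scar in $\Med$ along each side of $Q$. Keep the pairs of $\pi$ that have both legs on this side. The remaining legs are even in number, and none lies between the two legs of a kept pair. Join them, in order, to outer half-edges that are evenly spaced in the middle half of the side, at positions of alternating parity starting with an odd one. We call the resulting $2j$ edges \emph{through-edges}. Join the other outer half-edges in consecutive pairs.

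Within distance $\eta N$ of the corners, these scars are walls. Let $F^0$ be this family of scars. Let $F^\ep$ be the family obtained by removing the walls within distance $\ep N$ of the corners.

Seen from outside, the scars $F^0$ divide $\partial Q$ into alternating wired and free arcs, each of length at least $cN/J$. Let $E$ be the event that the outside configuration joins the through-edges as $\pi$ does. We claim that
\begin{equation}\label{eq:E}
\phi_{F^0}[E]\ge c(J)>0 .
\end{equation}
The pairing prescribes a non-crossing partition of the wired arcs, and the dual partition of the free arcs. Join the midpoints of the arcs in each class by a tree of tubes outside $Q$, of width $c(J)N$, with disjoint tubes for different classes. Only finitely many macroscopic geometries are needed. The event $E$ occurs if each class is connected inside its tubes, by primal paths for wired arcs and by dual paths for free arcs. A tube meets $\partial Q$ only along arcs that favour its connection. By the crossing estimates, each connection thus has probability at least $c(J)$, whatever the configuration outside its tubes. This proves \eqref{eq:E}.

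Let $s$ denote the signs of the through-edges, or of the corresponding legs. By \eqref{eq:vertex}, the conditional law in $Q$ given $s$ is the same under $\phi^\pi$ and under $\phi_{F^0}$. Given $E$, the law in $Q$ under $\phi_{F^0}$ is $\phi^\pi$, so $\phi_{F^0}[s]\ge c(J)\phi^\pi[s]$. It follows that
\begin{equation}\label{eq:s}
|\phi^\pi[X_N\sigma(a)]|\le\frac1{c(J)}\sum_s\big|\phi_{F^0}[X_N\sigma(a)\mathbf 1_s]\big| ,
\end{equation}
where the sum has at most $4^J$ terms.

\medskip\noindent\emph{Opening the corners.}
Given $\om$, the mean of $X_N\sigma(a)\mathbf 1_s$ involves only the loops through $a$ and the through-edges. By \eqref{eq:XL} it is at most $C(2J+1)$ in modulus. It is determined by the partition into loops of the edges at distance at least $\eta N/2$ from the corners. By Lemma~\ref{lem:tools}(b), replacing $F^0$ by $F^\ep$ changes the right side of \eqref{eq:s} by at most $C(J)(\ep/\eta)^{c_0}$.

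The function $\sigma(a)\mathbf 1_s$ is a product of four functions, one for each scar. By Lemma~\ref{lem:four}, $\phi_{F^\ep}[X_N\sigma(a)\mathbf 1_s]$ tends to $0$ uniformly in $\pi$, $a$ and $s$. With \eqref{eq:red},
\[
\limsup_{N\to\infty}\ \sup_{\Net,a}|\phi_\Net[X_N\sigma(a)]|\le C\eta^{c_0}+C(\eta)/J+C(J)(\ep/\eta)^{c_0}.
\]
Let $\ep\to0$, then $J\to\infty$, then $\eta\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For a Dobrushin domain, write $\Omega_t=\Omega\setminus\gamma[0,t]$. Its \emph{left boundary} consists of the wired arc and the left side of $\gamma[0,t]$. The rest is its \emph{right boundary}.

\begin{proposition}\label{prop:left}
There is a function $\ep(R)\to0$ such that the following holds. Take any Dobrushin domain of $\Lat$, any initial segment $\gamma[0,t]$, and any $z\in\Omega_t$ at distance at least $R$ from $\partial\Omega_t$. Then the conditional probability that $z$ lies to the left of $\gamma$ is within $\ep(R)$ of the harmonic measure of the left boundary of $\Omega_t$ seen from $z$.
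\end{proposition}

We first recall what is needed from \cite{KS}. Consider an annulus $A$ whose inner circle meets $\partial\Omega_t$. A crossing of $A$ is \emph{unforced} if it lies in a component of $A\cap\Omega_t$ that does not separate $\gamma(t)$ from $b$. Condition G2 of \cite{KS} asks that, at any stopping time, the conditional probability of a later unforced crossing be less than $\frac12$ once the ratio of the radii exceeds a constant. It has two consequences.
\begin{enumerate}[label=(K\arabic*)]
\item Consider a topological rectangle in $\Omega_t$ with two opposite sides both on the left boundary, or both on the right boundary. The conditional probability that $\gamma$ crosses it between the other two sides tends to $0$, uniformly, as their extremal distance tends to infinity \cite[Prop.~2.6]{KS}.
\item The conformal images of the curves in the unit disc are tight. Any subsequential limit is a Loewner curve, and the driving functions converge jointly with the curves. The limiting driving function $W$ is continuous, and $\sup_{s\le t}|W_s|$ has finite moments \cite[Thm.~1.5, Cor.~1.7 and Sec.~3]{KS}.
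\end{enumerate}

Condition G2 holds here. A non-separating component touches only one of the two boundaries. If it touches the left one, a crossing by $\gamma$ is accompanied by a dual crossing. The left boundary is wired, so by comparison of boundary conditions \eqref{eq:arm} bounds the probability of a dual crossing in any of these components. The right boundary is treated dually. Annuli of lattice size are handled by enlarging the constant.

\begin{proof}[Proof of Proposition~\ref{prop:left}]
Take a sequence of domains, initial segments and points $z_n$ whose distance $R_n$ to the boundary tends to infinity. Rescale by $1/R_n$ around $z_n$. Let $u_n(z)$ be the conditional probability that $z$ is to the left of $\gamma$. Let $\psi_n$ be a conformal map from $\bbD$ onto the rescaled slit domain with $\psi_n(0)=0$, and let $\Gamma_n$ be the preimage of the left boundary. Along a subsequence, $\psi_n$ converges locally uniformly to a conformal map $\psi$, and $\Gamma_n$ converges to an arc $\Gamma$, possibly degenerate.

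If $z$ and $z'$ are on different sides of $\gamma$, then $\gamma$ passes between them. By \eqref{eq:arm}, the functions $u_n$ are therefore asymptotically equicontinuous on compact subsets of $\psi(\bbD)$. Along a further subsequence they converge locally uniformly to a continuous function $u$.

Given $\gamma[0,t]$, the configuration has the law \eqref{eq:loop} for the network in which the visited vertices are replaced by their pairings. If $a$ denotes the edge that closes the interface into a loop, then
\[
u_n(z')-u_n(z)=\phi_\Net\big[\sigma(a)(h(z)-h(z'))\big].
\]
Apply Proposition~\ref{prop:harm} in a small square around any point of $\psi(\bbD)$, with $N$ proportional to $R_n$. It shows that $u$ is weakly harmonic, hence harmonic.

Let $\zeta$ be an interior point of $\Gamma$, at distance $2d$ from its endpoints, and let $w\in\bbD$ satisfy $|w-\zeta|<r$. If $\psi_n(w)$ is not to the left of $\gamma$, then $\psi_n^{-1}(\gamma)$ crosses $\bbD\cap\{r<|\cdot-\zeta|<d\}$. By (K1), $u\circ\psi$ tends to $1$ at $\zeta$. Likewise it tends to $0$ at interior points of the complementary arc. Being bounded and harmonic, $u\circ\psi$ is the harmonic measure of $\Gamma$. Evaluating at $0$ proves the proposition.
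\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Rad\'o's theorem, we may choose conformal maps from $(\bbD,-1,1)$ to $(\Omega_\delta,a_\delta,b_\delta)$ that converge uniformly on $\overline\bbD$. By (K2), it is enough to identify the driving function $W$ of a subsequential limit. Pass to the upper half-plane, with $a_\delta$ sent to $0$ and $b_\delta$ to $\infty$. Parametrise by capacity, and let $g_t$ be the Loewner maps.

Fix $t_0>0$ and $w$ with $\operatorname{Im}w\ge2\sqrt{t_0}+2$. For $t\le t_0$ the hull lies below height $2\sqrt{t_0}$. The preimage of $w$ thus stays at distance at least $c/\delta$, in lattice units, from the boundary of the slit domain. The harmonic measure of the left boundary seen from this point is $\frac1\pi\arg(g_t(w)-W_t)$. By Proposition~\ref{prop:left}, it is uniformly within $o(1)$ of a bounded martingale. In the limit, $\arg(g_t(w)-W_t)$ is therefore a martingale on $[0,t_0]$.

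As $w\to\infty$ along a ray,
\[
\arg(g_t(w)-W_t)=\arg w-\operatorname{Im}\Big(\frac{W_t}w+\frac{W_t^2-4t}{2w^2}\Big)+O(|w|^{-3}),
\]
where the error is in $L^1$ by the moment bound in (K2). Taking the ray of angle $\pi/4$, we find successively that $W_t$ and $W_t^2-4t$ are martingales. By L\'evy's theorem, $W/2$ is a standard Brownian motion. The limit is thus $\SLE$.
\end{proof}

\section{Discussion of the hypotheses}\label{sec:ext}

After Proposition~\ref{prop:rsw}, criticality is used only through the crossing estimates. The rest of the proof applies unchanged to inhomogeneous edge weights with the symmetries of $\Lat$, whenever these estimates hold.

The value $q=4$ enters through \eqref{eq:vertex}: independent signs on loops of weight $2$ give non-negative local weights on every planar graph. For $q<4$, the usual local weights for oriented loops carry complex phases, which on a general graph cannot be removed by a change of gauge. We know of no substitute for Lemma~\ref{lem:RP} in that case.

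For graphs with a rotation of angle $\pi/3$, one would need the analogue of Theorem~\ref{thm:DT}, and a comparison of rays adapted to six mirror directions in place of \eqref{eq:frame}.

\end{document}
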